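\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sens}{\mathsf{Sens}}
\newcommand{\Price}{\mathsf{Price}}

\begin{document}

\title{A Tight Communication Barrier for Deterministic Truthful\\ Combinatorial Auctions with Two Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider welfare maximization by deterministic truthful mechanisms in combinatorial auctions with submodular bidders. With two bidders, a second price auction for the bundle of all items gives a $2$-approximation. We prove that this is optimal: for every constant $\eps>0$, every deterministic truthful $(2-\eps)$-approximation needs $2^{\Omega(m)}$ bits of communication, and hence exponentially many value and demand queries. Here $m$ is the number of items.

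Algorithms that ignore incentives achieve a ratio below $\frac e{e-1}$, so truthful mechanisms are separated from algorithms for every number $n\ge 2$ of submodular bidders. Earlier communication separations required XOS or single minded valuations [Assadi, Khandeparkar, Saxena, and Weinberg, STOC'20; Ron, Thomas, Weinberg, and Zhang, FOCS'24].

The bound holds even for valuations of arbitrarily small constant curvature. For two such bidders a simple universally truthful mechanism has an expected ratio arbitrarily close to $1$. On this domain the gap between deterministic and randomized truthful mechanisms is therefore as large as it can be.
\end{abstract}

\section{Introduction}

In a \emph{combinatorial auction} a seller divides $m$ items among $n$ bidders. Bidder $i$ privately knows a valuation $v_i$, which assigns a value to every bundle, is monotone, and vanishes on the empty bundle. The seller wants disjoint bundles $S_1,\ldots,S_n$ with high \emph{welfare} $\sum_i v_i(S_i)$. A valuation consists of exponentially many numbers, so the seller can read only a small part of it. Usually she does so by \emph{value queries}, which ask for the value of a bundle, and by \emph{demand queries}, which ask for a most profitable bundle at given item prices. The most permissive model allows arbitrary messages and counts only the bits that are exchanged.

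The bidders are strategic, so the seller needs a \emph{truthful} mechanism, in which no bidder gains by acting as if he had another valuation. The VCG mechanism is truthful and optimal, but on rich domains it needs exponential communication. Approximation algorithms communicate little, but they are rarely truthful. Algorithmic Mechanism Design asks whether the two requirements together cost more than each of them does alone.

\subsection{The Main Result: Deterministic Mechanisms for Submodular Bidders}

Since the work of Lehmann, Lehmann, and Nisan \cite{LLN01}, the main test case has been \emph{submodular} valuations, where the marginal value of an item can only drop as the bundle grows. Without incentives, polynomially many demand queries give a ratio of $\frac43$ for two bidders \cite{F09}, and a ratio slightly below $\frac e{e-1}$ for any number of bidders \cite{FV10}.

Randomized truthful mechanisms have improved steadily. Dobzinski \cite{D16a} obtained a ratio of $O(\sqrt{\log m})$. It was reduced to $O((\log\log m)^3)$ \cite{AS19}, to $O((\log\log m)^2)$ \cite{AKS21}, and recently to $O(\log\log m)$ \cite{RS26}. For two submodular bidders, Qiu \cite{Q26} obtained a ratio of $\frac{1+\sqrt5}2$.

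Deterministic mechanisms have hardly moved. The best known ratio is $\min\{n,O(\sqrt{m/\log m})\}$ \cite{DNS05,QW24}, where the ratio $n$ comes from selling all items as one bundle in a second price auction. Strong lower bounds are known for mechanisms that use only value queries \cite{D11,DuV11}, for maximal in range mechanisms \cite{QW24}, and for protocols in which truthful play must be dominant even against behavior that matches no valuation \cite{DRV22,Q26}. None of these covers general truthful mechanisms with demand queries, whose power is posed as an open question in \cite{D16a}.

For general truthful mechanisms the main tool is taxation complexity \cite{D16b}. Assadi et al.\ \cite{AKSW20} used it to show that two XOS bidders cannot be guaranteed more than a $\frac34-\frac1{240}$ fraction of the optimum. Ron et al.\ \cite{RTWZ24} obtained further separations after adding single minded valuations to the domain, and asked whether similar results hold for submodular valuations. To our knowledge, the literature contains no communication lower bound for truthful mechanisms with submodular bidders beyond those that hold for all algorithms \cite{DV13}. We prove such a bound, and for two bidders it is exact.

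\vspace{0.1in}\noindent\textbf{Theorem:} For every constant $\eps>0$ and every $n\ge2$, every deterministic truthful mechanism for $n$ submodular bidders with approximation ratio $2-\eps$ uses $2^{\Omega(m)}$ bits of communication. This holds even if all valuations have curvature at most $\eps$.

\vspace{0.1in}\noindent A submodular valuation $v$ has \emph{curvature} at most $\kappa$ if every marginal value of every item $j$ is at least $(1-\kappa)v(\{j\})$. Curvature $0$ means additive valuations, for which VCG is optimal and efficient. By the theorem, any positive constant curvature moves the best ratio for two bidders from $1$ all the way to $2$. Incentives are the only cause, since giving each item to the bidder with the higher value for it loses at most a $\kappa$ fraction of the welfare. In contrast, for two subadditive bidders the ratio $2$ is optimal already without incentives \cite{EFNTW19}.

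We assume nothing about the mechanism except truthfulness and the approximation ratio. In particular it may leave items unsold, which the known characterizations for two bidders \cite{LMN03,DS08} do not allow. It need not be individually rational, and the protocol need not compute the payments.

\subsection{Intuition for the Proof}

Call the bidders Alice and Bob. There are many ordinary items and one special item $z$. Each bidder has a weight for each ordinary item, and a value for $z$ that we call his \emph{level}. By truthfulness, the valuation of each bidder determines a \emph{menu} of priced bundles from which the other bidder chooses.

\paragraph{Good bundles are sensitive.} We draw the weights from many scales, so that a bidder cannot tell from his own weights which items he should get. To beat a ratio of $2$ on the ordinary items, Bob's bundle must depend on Alice's weights. We also let every intermediate weight appear with small probability. Then Bob's bundle must distinguish between two \emph{adjacent} weights of Alice, and we call such a bundle \emph{sensitive}. A sensitive bundle is correlated with a vector $\alpha\in\{\pm1\}^m$ of low order bits of Alice's weights.

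\paragraph{Menus cannot remember a long list.} We give Bob a list of exponentially many random sign vectors. He gets a small bonus for any bundle that avoids $z$ and is correlated with a vector on the list. If $\alpha$ is not on the list, the bonus has no effect. If $\alpha$ is on the list, Bob's sensitive bundle earns it. Our only use of the communication bound is to show that Alice's profit in Bob's menu is essentially the same in both cases. The reason is that Alice can merge exponentially many nearby valuations into one submodular valuation, as long as she cares only about bundles of one size. A menu that treated the listed vectors differently would then let the bidders solve a problem much like set disjointness. This is a local and approximate version of the taxation argument of \cite{D16b}. Submodular functions with exponentially many peaks were used before in \cite{DV13}.

\paragraph{The special item goes unsold.} Set Bob's level slightly above the threshold at which he buys $z$. If $\alpha$ is not on his list, Bob takes $z$, so Alice does not. If $\alpha$ is on his list, the bonus makes Bob decline $z$. Alice's profits are unchanged, so she declines $z$ as well.

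At low levels the mechanism can afford to waste $z$, but only by dividing the ordinary items well. So now \emph{Alice's} bundle is sensitive, in the menu of a Bob whose level is above his threshold. We exchange the roles and repeat. Each round raises one of the levels by a fixed amount and returns to the same distribution of valuations. After a bounded number of rounds the mechanism wastes $z$ when $z$ is worth more than all other items together, which is a contradiction.

\subsection{Randomized Mechanisms}

Together with the mechanism of \cite{Q26}, our theorem separates deterministic from universally truthful mechanisms for two submodular bidders. For small curvature the separation is extreme. However, no randomized mechanism beats $2$ with probability tending to one.

\vspace{0.1in}\noindent\textbf{Theorem:} For two bidders with curvature at most $\kappa$ there is a universally truthful mechanism with expected ratio $1+O(\sqrt\kappa)$ that makes $O(m)$ value and demand queries. For every constant $\eps>0$, every universally truthful mechanism for submodular bidders with subexponential communication misses the ratio $2-\eps$ with constant probability on some instance.

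\subsection{Open Questions}

Our bound does not grow with $n$. Thus we do not settle the conjecture of \cite{D16a} that deterministic mechanisms with demand queries cannot do much better than $\sqrt m$. With more bidders, the mechanism can try to give $z$ to a bidder whose valuation does not affect the bundles of the others, and our argument does not rule this out. It would be interesting to know whether the deterministic ratio grows with $n$ even at small curvature. The best universally truthful ratio for two submodular bidders is also unknown.

\section{Preliminaries}

\subsection{Valuations and Communication}

It is convenient to have $m+1$ items: a set $M$ of $m$ ordinary items and a special item $z$. We write $v(j\mid S)=v(S\cup\{j\})-v(S)$ for $j\notin S$. For $w\in\mathbb R^M$ and a bundle $S$, let
\[
w(S)=\frac1m\sum_{j\in S\cap M}w_j .
\]
In particular $\one(S)=|S\cap M|/m$.

Let $\mathcal V_\kappa$ be the set of normalized, monotone, submodular valuations of curvature at most $\kappa$ whose values are multiples of $m^{-3}$ in $[0,m]$. On this domain a value or demand query is answered with $O(m)$ bits, so communication lower bounds imply query lower bounds. A mechanism \emph{uses $C$ bits} if it has a deterministic protocol with at most $C$ bits whose transcript determines the allocation. We use the rectangle property of protocols: if the inputs $(x,y)$ and $(x',y')$ have the same transcript, then so does $(x,y')$.

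\subsection{Truthfulness and Menus}

A deterministic mechanism is \emph{truthful} if, for every report of the others, each bidder maximizes his value minus his payment by reporting his true valuation. A \emph{universally truthful} mechanism is a distribution over such mechanisms.

Consider two bidders, and fix the valuation $u$ of one of them. The \emph{menu of $u$} is the set of bundles that the other bidder can obtain by some report. By truthfulness, each bundle $S$ in the menu has a single price $p_u(S)$, and the other bidder receives a most profitable bundle. Subtracting a constant from all prices changes no choice, so we assume that the cheapest bundle in each menu has price $0$. For any set function $g$, define the \emph{profit}
\[
P_u(g)=\max_S\,\bigl(g(S)-p_u(S)\bigr),
\]
where $S$ ranges over the menu of $u$. Then $P_u(0)=0$ and $|P_u(g)-P_u(g')|\le\max_S|g(S)-g'(S)|$.

\subsection{Probabilistic Tools}

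By \emph{concentration} we mean the bounded differences inequality. If a function of $m$ independent variables changes by $O(1/m)$ when one variable changes, then it deviates from its mean by a given positive constant with probability $e^{-\Omega(m)}$. We also need a consequence of reverse hypercontractivity.

\begin{proposition}[Mossel, Oleszkiewicz, and Sen \cite{MOS13}]\label{prop:mos}
Let $\mu$ be a distribution with full support on $\Lambda\times\Lambda$, where $\Lambda$ is finite. There is $K$, depending only on $\mu$, with the following property. Let $(a_j,b_j)_{j\le m}$ be independent samples from $\mu$, and let $G,G'\subseteq\Lambda^m$ satisfy $\Pr[a\in G]\ge p$ and $\Pr[b\in G']\ge p$. Then $\Pr[a\in G\text{ and }b\in G']\ge p^K$.
\end{proposition}

\section{The Construction}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is $c>0$ such that, for all large $m$, every deterministic truthful mechanism for two bidders with valuations in $\mathcal V_\eps$ and approximation ratio $2-\eps$ uses more than $2^{cm}$ bits.
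\end{theorem}

The bound for $n>2$ follows by giving the other bidders the zero valuation and regarding their items as unsold.

\paragraph{Parameters.} Let $L=\lceil25/\eps\rceil$ and $\beta=\eps/10$. Let $\sigma$ be a negative power of $2$ that is sufficiently small in terms of $\eps$, and set
\[
\delta=\sigma^2,\quad r=\sigma^6,\quad J=\sigma^{-7},\quad \tau=\sigma^8,\quad H=\sigma^{40},\quad \rho=\sigma^{50},\quad Q=\sigma^{-80},\quad \gamma=\sigma^{130}.
\]
None of these depends on $m$. Finally, let $N=\lceil2^{2cm}\rceil$. The constant $c>0$ is so small that each of the $e^{-\Omega(m)}$ tail bounds below survives a union bound over $4N^2$ events.

Assume for contradiction that for infinitely many $m$ there is a mechanism as in the theorem that uses at most $2^{cm}\le\sqrt N$ bits. All asymptotic statements refer to this sequence. \emph{With high probability} means with probability $1-o(1)$, and \emph{with constant probability} means with probability bounded away from $0$. If a union of boundedly many events has constant probability, then along a subsequence one of them does. We pass to such subsequences without comment, and we do so only finitely many times.

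\paragraph{Basic valuations.} Let $\Lambda=\{1,1+\sigma,1+2\sigma,\ldots,L^L\}$. A \emph{level} is a multiple of $8\gamma$ in $[1,12L]$. Given \emph{weights} $w\in\Lambda^M$, \emph{noise} $\xi\in\{1,\ldots,J\}^M$ and a level $V$, define the \emph{basic valuation}
\[
v^V(S)=w(S)-\frac\beta2\,\one(S)^2+
\begin{cases}\beta\,\one(S)+\tau\,\xi(S)&\text{if }z\notin S,\\ V&\text{if }z\in S.\end{cases}
\]
A set function $g$ is \emph{mild} if for all bundles $S$ and all distinct $j,k\in M\setminus S$,
\[
|g(S)|\le\frac\beta2,\qquad |g(j\mid S)|\le\frac\beta{4m},\qquad g(j\mid S\cup\{k\})-g(j\mid S)\le\frac\beta{2m^2}.
\]

\begin{claim}\label{claim:valid}
Let $f$ be a basic valuation plus a mild function, multiplied by a constant in $(0,1]$. For large $m$, rounding the values of $f-f(\emptyset)$ down to multiples of $m^{-3}$ gives a valuation in $\mathcal V_\eps$.
\end{claim}

The proof is in the appendix. When a bidder \emph{reports} such a function $f$, we mean that he reports this rounded valuation. The bundle he receives maximizes his profit under $f$ up to $m^{-3}$.

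\paragraph{Lists.} A collection of vectors in $\{\pm1\}^M$ is \emph{spread} if every two members satisfy $|\langle y,y'\rangle|\le\gamma^2m/2$. With high probability, $2N$ uniformly random vectors are spread.

\begin{claim}\label{claim:sparse}
Let $x\in[-1,1]^M$ and $s\ge\gamma$. At most $2/s^2$ members $y$ of a spread collection satisfy $|\langle y,x\rangle|\ge sm$.
\end{claim}
\begin{proof}
Suppose that $k$ members do. Add them with the signs of their inner products with $x$. By Cauchy--Schwarz, $(ksm)^2\le m\,(km+k^2\gamma^2m/2)$. Hence $ks^2/2\le1$.
\end{proof}

Fix a smooth nondecreasing function $\chi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. A \emph{list} is a sequence $Y=(y_1,\ldots,y_N)$ of vectors in $\{\pm1\}^M$. If $Y$ is spread and $z\notin S$, define the \emph{bonus}
\[
h_Y(S)=H\cdot\chi\Bigl(\sum_{i=1}^N\chi\bigl(y_i(S)/r\bigr)\Bigr).
\]
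In all other cases $h_Y(S)=0$. For a spread list and $z\notin S$, the bonus is $H$ if some $y_i(S)\ge r$, and it is $0$ if all $y_i(S)\le r/2$.

The bonus is mild. To see this, extend its formula to $[0,1]^M$. By Claim~\ref{claim:sparse}, at every point at most $8/r^2$ terms of the sum have a nonzero derivative. So the first partial derivatives are $O(Hr^{-3}/m)$ and the second ones are $O(Hr^{-6}/m^2)$, with absolute constants, and $Hr^{-6}=\sigma^4$.

\paragraph{The distribution.} Let $\mu$ be the symmetric distribution on $\Lambda\times\Lambda$ that is the sum of three parts:
\begin{enumerate}
\item mass $L^{-\ell}$ on each of $(L^\ell,L^{\ell-1})$ and $(L^{\ell-1},L^\ell)$, for $\ell=1,\ldots,L$;
\item mass $\sigma^3$ on every pair;
\item the remaining mass on $(1,1)$.
\end{enumerate}
Since $|\Lambda|\le L^L/\sigma$, the second part has total mass at most $L^{2L}\sigma\le L^{-L}$.

In the \emph{main experiment} we draw $(a_j,b_j)$ from $\mu$, independently for each $j\in M$. Alice has weights $a$ and Bob has weights $b$. Each bidder also gets independent uniform noise and an independent uniform list, $Y_A$ for Alice and $Y_B$ for Bob. For every level $V$, let $v_A^V$ be Alice's basic valuation and let $u_A^V=v_A^V+h_{Y_A}$. Define $v_B^W$ and $u_B^W$ for Bob in the same way. We study the mechanism on the profiles $(u_A^V,u_B^W)$, for all pairs of levels simultaneously.

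\paragraph{Sensitive bundles.} For $s,t\in\Lambda$ and a bundle $T$, let
\[
\pi_{s,t}(T)=\frac{|\{j\in T\cap M:(a_j,b_j)=(s,t)\}|}{m\,\mu(s,t)} .
\]
A \emph{test} for Bob is given by $s,s',t\in\Lambda$ with $|s-s'|=\sigma$. It is the set function
\[
\lambda(T)=\begin{cases}\pi_{s,t}(T)-\pi_{s',t}(T)&\text{if }z\notin T,\\0&\text{if }z\in T.\end{cases}
\]
Each item contributes at most $\sigma^{-3}/m$ in absolute value. A bundle $T$ is \emph{sensitive} for Bob if $\lambda(T)\ge\delta$ for one of his tests. Tests and sensitive bundles for Alice are defined by exchanging the two coordinates. The numbers of tests and of levels are constants.

\paragraph{Two statistics of a menu.} Let $P$ be the profit in the menu of $u_A^V$. Bob's \emph{threshold} $\theta_B(V)\in[1,\infty]$ is defined by the condition that, at each level $W$, his best profit under $v_B^W$ from a bundle containing $z$ equals
\begin{equation}\label{eq:threshold}
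P(v_B^1)+W-\theta_B(V).
\end{equation}
The threshold is infinite if the menu has no such bundle. Bundles without $z$ give profit at most $P(v_B^1)$, and $P(v_B^W)=P(v_B^1)+\max\{0,W-\theta_B(V)\}$. Bob's \emph{sensitivity} is
\[
\Gamma_B(V)=\max_\lambda P(v_B^1+\rho\lambda)-P(v_B^1),
\]
where $\lambda$ ranges over his tests. Neither statistic depends on Bob's list. Define $\theta_A(W)$ and $\Gamma_A(W)$ symmetrically, using the menu of $u_B^W$.

\section{Analysis: Auxiliary Lemmas}

\subsection{Consequences of the Approximation Ratio}

The next lemma is the only place where the approximation ratio is used.

\begin{lemma}\label{lem:welfare}
With high probability over the weights, the following hold for every profile $(u_A^V,u_B^W)$.
\begin{enumerate}
\item[(i)] If $z$ is unsold, or if $V,W\le2$, then every bidder who does not get $z$ gets a sensitive bundle.
\item[(ii)] If $z$ is unsold, then $V,W\le3L$.
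\item[(iii)] If one bidder has level $11L$ and the other has level at most $4L$, then the former gets $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
With high probability $\pi_{s,t}(M)=1\pm o(1)$ for all $s,t$. Suppose that Alice gets $S$ and Bob gets $T$. Up to an error of $\frac12$, the welfare is the level of the bidder who gets $z$, if there is one, plus
\begin{equation}\label{eq:weights}
a(S)+b(T)=\sum_{s,t}\mu(s,t)\bigl(s\,\pi_{s,t}(S)+t\,\pi_{s,t}(T)\bigr).
\end{equation}
The second and third parts of $\mu$ each contribute at most $1+o(1)$ to \eqref{eq:weights}. The first part contributes at most $2L+o(1)$, and it contributes $2L-o(1)$ if every item goes to the bidder with the higher weight. So $OPT\ge2L-1+\max\{V,W\}$, and the welfare of any allocation is at most $2L+3$ plus the level of the bidder who gets $z$.

The mechanism obtains at least $OPT/2$. If $z$ is unsold, this gives $\max\{V,W\}\le2L+7\le3L$, which is (ii). If (iii) fails, the welfare is at most $6L+3$ while $OPT\ge13L-1$, which is impossible.

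For (i), suppose that $z\notin T$ and that $T$ is not sensitive for Bob. Walking along $\Lambda$ gives $|\pi_{s,t}(T)-\pi_{1,t}(T)|\le|\Lambda|\delta\le1/L$ for all $s,t$. Put $t_\ell=\pi_{1,L^\ell}(T)$. In the first part of $\mu$, up to $o(1)$, the pair $(L^{\ell-1},L^\ell)$ contributes at most $t_\ell+2/L$ to \eqref{eq:weights}, and the pair $(L^\ell,L^{\ell-1})$ contributes at most $1-t_{\ell-1}+2/L$. The sum over $\ell$ telescopes to at most $L+5+o(1)$. Hence the welfare is at most $L+10$. But $OPT\ge2L$, so the welfare is at least $2L/(2-\eps)\ge L+\eps L/2>L+10$, a contradiction. The argument for Alice is symmetric.
\end{proof}

\subsection{An Independent List Has No Effect}

A bidder's list is \emph{idle} if, in every profile $(u_A^V,u_B^W)$, the bundle he receives maximizes his profit under his \emph{basic} valuation up to $m^{-3}$.

\begin{lemma}\label{lem:idle}
Suppose that a bidder's noise and list are uniform and independent, and that they are independent of his weights and of the other bidder's valuations. Then his list is idle with high probability.
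\end{lemma}
\begin{proof}
Fix his weights and the menu that he faces. The bonus is nonnegative, so it suffices to show that the bundle he receives has bonus $0$. This is clear if the bundle contains $z$. So assume that the menu has a bundle without $z$, and let $F(\xi)$ be the best profit from such a bundle under the basic valuation with noise $\xi$. We allow any $\xi\in\mathbb Z^M$ here. Changing one coordinate by $1$ changes $F$ by at most $\tau/m$.

Let $y$ be a uniform sign vector. If we clip each coordinate of $\xi+y$ to $\{1,\ldots,J\}$, we obtain uniform noise again. Each coordinate is clipped with probability $1/J$, and then by exactly $1$. Hence $E[F(\xi+y)]\le E[F(\xi)]+\tau/J$. By concentration and a union bound, with high probability
\[
F(\xi+y_i)\le F(\xi)+3\tau/J\qquad\text{for all }i\le N .
\]
Suppose that the bidder receives a bundle $S$ without $z$. The bonus is at most $H$, so his basic profit from $S$ is at least $F(\xi)-2H$. Therefore $F(\xi+y_i)\ge F(\xi)-2H+\tau y_i(S)$. This gives $y_i(S)\le3/J+2H/\tau\le r/2$ for all $i$, so the bonus of $S$ is $0$. A union bound over the levels of the other bidder completes the proof.
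\end{proof}

If Bob's list is idle, then \eqref{eq:threshold} and the definition of $\Gamma_B$ give three implications for the profile $(u_A^V,u_B^W)$:
\begin{equation}\label{eq:idle}
\begin{aligned}
\text{Bob gets }z&\ \Longrightarrow\ \theta_B(V)\le W+m^{-3},\\
\text{Bob does not get }z&\ \Longrightarrow\ \theta_B(V)\ge W-m^{-3},\\
\text{Bob gets a sensitive bundle}&\ \Longrightarrow\ \Gamma_B(V)\ge\rho\delta-m^{-3}.
\end{aligned}
\end{equation}
For the third, note that a sensitive bundle avoids $z$. It therefore has the same profit under $v_B^1$ as under $v_B^W$, and $P(v_B^W)\ge P(v_B^1)$. The symmetric implications hold for Alice.

\subsection{A Menu Does Not Remember the List}

We now use the bound on the communication. A \emph{family} consists of the set functions
\[
g_\alpha(S)=v(S)+\frac1m\sum_{j\in S\cap M}\bigl(e^S_j+\alpha_jd^S_j\bigr),\qquad\alpha\in\{\pm1\}^M .
\]
Here $v$ is a basic valuation, and the vectors $e^S,d^S\in[-\sigma,\sigma]^M$ depend only on whether $z\in S$. The maximum of many members of a family need not be submodular. The next lemma, proved in the appendix, gives a submodular substitute that is accurate on bundles of one size and is never much too large.

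\begin{lemma}\label{lem:layer}
Let $X$ be a spread collection with $|X|>2/\gamma^2$, let $d\in[-\sigma,\sigma]^M$, and let $0\le k\le m$. There is a submodular function $F:2^M\to\mathbb R$ with $|F(S)|\le\beta/8$ and $|F(j\mid S)|\le\beta/(8m)$ such that
\[
F(S)-\max_{y\in X}\frac1m\sum_{j\in S}y_jd_j
\]
is at most $\gamma/100$ for all $S$, and at least $-\gamma/100$ when $|S|=k$.
\end{lemma}

\begin{lemma}\label{lem:protocol}
Fix a family. Suppose that Alice holds a spread collection $X$ with $|X|>2/\gamma^2$, and Bob holds $u\in\mathcal V_\eps$. There is a deterministic protocol with $O(m\sqrt N)$ bits whose transcript determines $\max_{y\in X}P_u(g_y)$ up to $\gamma/10$.
\end{lemma}
\begin{proof}
For each $k\in\{0,\ldots,m\}$, apply Lemma~\ref{lem:layer} to each of the two vectors $d^S$. Let $F_k(S)$ be the value on $S\cap M$ of the function obtained for $d^S$, and put $f_k(S)=v(S)+e^S(S)+F_k(S)$. Then $f_k-v$ is mild. We have $f_k\le\max_{y\in X}g_y+\gamma/100$ everywhere, and $f_k\ge\max_{y\in X}g_y-\gamma/100$ on bundles with $k$ ordinary items. Hence $\max_kP_u(f_k)$ is within $\gamma/100$ of $\max_{y\in X}P_u(g_y)$.

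To estimate $P_u(f)$ for $f=f_k$ we use the usual envelope formula. Let $K$ be a large constant. For $i=1,\ldots,K$, run the mechanism with the reports $\frac iKf$ and $u$, and let $S_i$ be Alice's bundle. Then
\[
P_u\Bigl(\frac{i\pm1}Kf\Bigr)\ge P_u\Bigl(\frac iKf\Bigr)\pm\frac{f(S_i)}K-m^{-3}.
\]
Summing these inequalities for each sign, and using $P_u(0)=0$, shows that $\frac1K\sum_if(S_i)$ is within $2\max_S|f(S)|/K+o(1)$ of $P_u(f)$. The values of $f$ are bounded by a constant, so for a suitable $K$ this error is below $\gamma/100$. Alice computes the estimate for every $k$, and announces the largest one to precision $\gamma/100$ using $O(1)$ more bits.
\end{proof}

\begin{lemma}\label{lem:forget}
Fix a family, and write $\bar P_u=E_\alpha[P_u(g_\alpha)]$ for uniform $\alpha$. Fix any map from lists $Y$ to valuations $u(Y)\in\mathcal V_\eps$ of Bob. For a uniform list $Y$ and a uniform index $i\le N$, with high probability
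\[
\bigl|P_{u(Y)}(g_{y_i})-\bar P_{u(Y)}\bigr|\le\gamma .
\]
The error probability tends to $0$ uniformly over families and maps.
\end{lemma}
\begin{proof}
Draw a pool of $2N$ uniform vectors $y_{i,0},y_{i,1}$ and a uniform string $x\in\{0,1\}^N$. Let the list be $(y_{i,x_i})_{i\le N}$, and let $u_x$ be the resulting valuation. The other $N$ vectors are \emph{unlisted} for $x$. Call $x$ \emph{regular} if every unlisted $y$ satisfies $|P_{u_x}(g_y)-\bar P_{u_x}|\le\gamma/10$. The unlisted vectors are independent of the list. So, by concentration, with high probability the pool is spread and $x$ is regular.

Fix a spread pool. Index $i$ is \emph{high} for $x$ if $P_{u_x}(g_{y_{i,x_i}})>\bar P_{u_x}+\gamma$, and \emph{low} if $P_{u_x}(g_{y_{i,x_i}})<\bar P_{u_x}-\gamma$. It suffices to show that only an $o(1)$ fraction of all strings are regular and have at least $N/m$ high indices, and likewise for low indices.

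For each such string we choose a collection $X(x)$ below. The \emph{signature} of $x$ consists of the transcript of Lemma~\ref{lem:protocol} on $(X(x),u_x)$ and the integer $\lfloor10\bar P_{u_x}/\gamma\rfloor$. There are $2^{O(m\sqrt N)}$ signatures.

First consider regular strings with at least $N/m$ high indices. Let $X(x)$ be the collection of unlisted vectors. Suppose that $x$ and $x'$ have the same signature. By the rectangle property, $(X(x'),u_x)$ has the same transcript as $(X(x'),u_{x'})$. Therefore
\[
\max_{y\in X(x')}P_{u_x}(g_y)\le\max_{y\in X(x')}P_{u_{x'}}(g_y)+\frac{2\gamma}{10}\le\bar P_{u_{x'}}+\frac{3\gamma}{10}\le\bar P_{u_x}+\frac{4\gamma}{10}.
\]
If $i$ is high for $x$, it follows that $y_{i,x_i}\notin X(x')$, that is, $x'_i=x_i$.

Next consider regular strings with at least $N/m$ low indices. Now let $X(x)$ consist of the vectors $y_{i,x_i}$ with $i$ low. If $x$ and $x'$ have the same signature, the rectangle property gives
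\[
\max_{y\in X(x)}P_{u_{x'}}(g_y)\le\max_{y\in X(x)}P_{u_x}(g_y)+\frac{2\gamma}{10}\le\bar P_{u_x}-\frac{8\gamma}{10}\le\bar P_{u_{x'}}-\frac{7\gamma}{10}.
\]
Since $x'$ is regular, no vector of $X(x)$ is unlisted for $x'$. So $x'_i=x_i$ whenever $i$ is low for $x$.

In both cases a signature is shared by at most $2^{N-N/m}$ strings. The fraction of strings in question is thus at most $2^{O(m\sqrt N)-N/m}=o(1)$.
\end{proof}

\section{Analysis: The Main Proof}

We track two kinds of statements about the main experiment.

\begin{definition}
Let $x\ge1$.
\begin{itemize}
\item $\Sens_A(x)$ holds if there is a set of $2Q$ levels in $[x,4L]$ such that, with constant probability, $\Gamma_B(V)\ge\rho\delta/2$ for all $V$ in the set.
\item $\Price_B(x)$ holds if there is a set of $Q$ levels in $[1,4L]$ such that, with constant probability, $\Gamma_B(V)\ge\rho\delta/4$ and $\theta_B(V)\ge x-\gamma$ for all $V$ in the set.
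\end{itemize}
The statements $\Sens_B(x)$ and $\Price_A(x)$ are obtained by exchanging the bidders.
\end{definition}

In words, $\Sens_A(x)$ says that Alice offers Bob sensitive bundles even when her own level is at least $x$. The statement $\Price_B(x)$ says that Bob is offered sensitive bundles in menus where he needs a level of about $x$ to buy $z$. The construction is symmetric, so every lemma also holds with the bidders exchanged.

\subsection{Step I: Sensitivity at Low Levels}

\begin{lemma}\label{lem:start}
At least one of $\Sens_A(1)$ and $\Sens_B(1)$ holds.
\end{lemma}
\begin{proof}
Take $4Q$ levels in $[1,2]$, and consider the $(4Q)^2$ profiles in which both bidders use these levels. In each profile some bidder does not get $z$. So one bidder, say Bob, does not get $z$ in at least half of them. Then at one of his levels he does not get $z$ against $2Q$ different levels $V$ of Alice. By Lemma~\ref{lem:welfare}(i), Lemma~\ref{lem:idle} and \eqref{eq:idle}, with high probability $\Gamma_B(V)\ge\rho\delta/2$ for all these $V$. There are boundedly many choices of the bidder and the set of levels, so one choice occurs with constant probability.
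\end{proof}

\subsection{Step II: Only One Bidder Gets the Special Item}

\begin{lemma}\label{lem:conflict}
If $\Sens_A(x_A)$ and $\Sens_B(x_B)$ hold, then $\Price_A(x_A)$ or $\Price_B(x_B)$ holds.
\end{lemma}
\begin{proof}
Let $\mathcal Q_A$ and $\mathcal Q_B$ be the two sets of $2Q$ levels. Condition on Alice's weights, noise and list. This fixes her menus. Bob's weight and noise are still independent across items, and each item affects $\Gamma_B(V)$ by $O(1/m)$. So with high probability $\Gamma_B(V)$ is within $\rho\delta/12$ of its conditional mean.

Let $\mathcal F_A$ be the event that this conditional mean is at least $\rho\delta/3$ for all $V\in\mathcal Q_A$. It depends only on Alice's weights, noise and list. Define $\mathcal F_B$ symmetrically. By the hypotheses, both events have probability at least some constant $p>0$.

Let $G$ be the set of weight vectors $a$ with $\Pr[\mathcal F_A\mid a]\ge p/2$, and define $G'$ likewise for Bob. Each of these sets has probability at least $p/2$. Given the weights, $\mathcal F_A$ and $\mathcal F_B$ are independent. By Proposition~\ref{prop:mos}, they occur together with probability at least $(p/2)^{K+2}$. So with constant probability both lists are idle, $\Gamma_B(V)\ge\rho\delta/4$ for all $V\in\mathcal Q_A$, and $\Gamma_A(W)\ge\rho\delta/4$ for all $W\in\mathcal Q_B$.

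Consider the profiles with $(V,W)\in\mathcal Q_A\times\mathcal Q_B$. One bidder, say Bob, does not get $z$ in at least half of them. Then at some level $W\ge x_B$ he does not get $z$ against $Q$ different levels $V\in\mathcal Q_A$. By \eqref{eq:idle}, $\theta_B(V)\ge x_B-\gamma$ for all these $V$. As before, one choice of the bidder and the set of levels occurs with constant probability.
\end{proof}

\subsection{Step III: Raising the Level}

\begin{lemma}\label{lem:raise}
If $\Price_B(x)$ holds, then $\Sens_B(x+H/10)$ holds.
\end{lemma}
\begin{proof}
Consider the $Q$ levels given by $\Price_B(x)$. By Lemma~\ref{lem:welfare}(iii) and \eqref{eq:idle}, with high probability Bob's thresholds against them are all below $12L$. Cut $[1,12L]$ into windows of length $H/10$. There are fewer than $Q$ windows, so two of the thresholds share a window. Hence we can fix levels $V<V'$, a number $\theta\ge x-\gamma-H/10$, and a test $\lambda$ of Bob such that the following event $\mathcal E$ has probability at least a constant $p>0$:
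\[
\theta_B(V),\ \theta_B(V')\in[\theta,\theta+H/10]
\qquad\text{and}\qquad
P(v_B^1+\rho\lambda)\ge P(v_B^1)+\rho\delta/4 .
\]
Here $P$ is the profit in the menu of $u_A^V$, and $\theta\le11L+1$. Let $\mathcal W$ be a set of $2Q$ levels in $[\theta+H/4,\theta+H/2]$. Such a set exists because $H/(32\gamma)>2Q+1$. All its levels are at least $x+H/10$. We will show that $\mathcal W$ witnesses $\Sens_B(x+H/10)$.

\paragraph{Two experiments.} Let $s,s',t$ define the test $\lambda$. We generate the weights from a uniform vector $\alpha\in\{\pm1\}^M$. Each item $j$ is \emph{movable} with probability $2\sigma^3$, independently of the other items and of $\alpha$. A movable item has weights $(s,t)$ if $\alpha_j=1$ and $(s',t)$ if $\alpha_j=-1$. Every other item gets its weights from $\mu$ with mass $\sigma^3$ removed from each of these two pairs, renormalized. Altogether the items receive independent samples from $\mu$.

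The \emph{base} consists of the set of movable items, the weights of the other items, and the noise of both bidders. The base and $Y_B$ determine Bob's valuations. We compare two ways to choose $\alpha$:
\begin{itemize}
\item In the \emph{fresh} experiment, $\alpha$ is independent of the base and the lists. This is the main experiment.
\item In the \emph{planted} experiment, $\alpha$ is a uniformly random entry of Bob's list $Y_B$.
\end{itemize}
The triple $(\text{base},\alpha,Y_A)$ has the same distribution in both experiments, and it determines $\mathcal E$. The pair $(\text{base},Y_B)$ also has the same distribution in both. Lemma~\ref{lem:welfare} applies in both. Lemma~\ref{lem:idle} applies to Alice in both, and to Bob in the fresh experiment.

Fix the base, and let $g$ be one of $v_A^1$, $v_A^{V'}$, or $v_A^1+\rho\lambda'$ for a test $\lambda'$ of Alice. As $\alpha$ varies, $g$ ranges over a family. Indeed, $\alpha_j$ affects only the coefficient of item $j$, and this coefficient is an affine function of $\alpha_j$. The weight $a_j$ moves by at most $\sigma$, and the test adds at most $\rho\sigma^{-3}\le\sigma/2$ in absolute value. For $W\in\mathcal W$, let $P_W(g)$ be the profit in the menu of $u_B^W$. Let $\bar P_W(g)$ be its average over uniform $\alpha$, with the base and $Y_B$ fixed. With high probability, for all these $g$ and $W$,
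\begin{align}
|P_W(g)-\bar P_W(g)|&\le\gamma/4&&\text{in the fresh experiment},\label{eq:fresh}\\
|P_W(g)-\bar P_W(g)|&\le\gamma&&\text{in the planted experiment}.\label{eq:planted}
\end{align}
The first bound is concentration. The second is Lemma~\ref{lem:forget}, applied for each base.

\begin{claim}\label{claim:alice}
In the planted experiment, with constant probability $\mathcal E$ holds and Alice does not get $z$ in any profile $(u_A^V,u_B^W)$ with $W\in\mathcal W$.
\end{claim}
\begin{proof}
We start in the fresh experiment. Suppose that $\mathcal E$ holds, that both lists are idle, and that \eqref{eq:fresh} holds. Every $W\in\mathcal W$ exceeds $\theta_B(V')$ by at least $H/10$. By \eqref{eq:idle}, Bob gets $z$ in the profile $(u_A^{V'},u_B^W)$. So Alice does not, and $P_W(v_A^{V'})\le P_W(v_A^1)+m^{-3}$. Hence
\begin{equation}\label{eq:declines}
\bar P_W(v_A^{V'})\le\bar P_W(v_A^1)+\gamma\qquad\text{for all }W\in\mathcal W .
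\end{equation}
Let $\mathcal B$ be the event that \eqref{eq:declines} fails. We have shown that $\Pr[\mathcal E\cap\mathcal B]=o(1)$ in the fresh experiment. The event $\mathcal B$ is determined by the base and $Y_B$. So in the fresh experiment $\mathcal E$ and $\mathcal B$ are independent given the base.

Let $\mathcal G$ be the event that $\Pr[\mathcal E\mid\text{base}]\ge p/2$. Then
\[
\Pr[\mathcal G\cap\mathcal E]\ge p/2
\qquad\text{and}\qquad
\Pr[\mathcal G\cap\mathcal B]\le\frac2p\cdot o(1)=o(1).
\]
Each of these two probabilities is the same in the planted experiment. So in the planted experiment, with probability at least $p/2-o(1)$, we have $\mathcal E$, \eqref{eq:declines} and \eqref{eq:planted}, and Alice's list is idle. In this case $P_W(v_A^{V'})\le P_W(v_A^1)+3\gamma$, which means that $\theta_A(W)\ge V'-3\gamma\ge V+5\gamma$. By \eqref{eq:idle}, Alice does not get $z$ at level $V$.
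\end{proof}

\begin{claim}\label{claim:bob}
In the planted experiment, with high probability, if $\mathcal E$ holds then Bob does not get $z$ in any profile $(u_A^V,u_B^W)$ with $W\in\mathcal W$.
\end{claim}
\begin{proof}
Let $T$ attain $P(v_B^1+\rho\lambda)$, with ties broken by a fixed rule. If $\mathcal E$ holds, then $\lambda(T)\ge\delta/4$, and in particular $z\notin T$. Also, the profit of $T$ under $v_B^1$ is at least $P(v_B^1)-\rho\sigma^{-3}\ge P(v_B^1)-H/10$.

Condition on the weights, the noise and $Y_A$. This determines $T$ and $\mathcal E$. The coordinates of $\alpha$ remain independent. The mean of $\alpha_j$ is $\sigma^3/\mu(s,t)$ if $(a_j,b_j)=(s,t)$, it is $-\sigma^3/\mu(s',t)$ if $(a_j,b_j)=(s',t)$, and it is $0$ otherwise. So on $\mathcal E$ the conditional mean of $\alpha(T)$ is $\sigma^3\lambda(T)\ge\sigma^5/4\ge2r$. By concentration, $\alpha(T)\ge r$ with high probability.

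The vector $\alpha$ is on Bob's list, and the list is spread with high probability. Then $T$ earns the full bonus, and its profit under $u_B^W$ is at least $P(v_B^1)+9H/10$. A bundle containing $z$ earns no bonus. By \eqref{eq:threshold}, its profit is at most $P(v_B^1)+W-\theta\le P(v_B^1)+H/2$. So Bob does not get $z$.
\end{proof}

By the two claims, in the planted experiment, with constant probability $z$ is unsold in all the profiles $(u_A^V,u_B^W)$ with $W\in\mathcal W$. By Lemma~\ref{lem:welfare}(ii), all levels in $\mathcal W$ are at most $3L$. By Lemma~\ref{lem:welfare}(i), Alice's bundle is sensitive in each of these profiles. By \eqref{eq:idle}, $\Gamma_A(W)\ge\rho\delta-m^{-3}$. So by \eqref{eq:planted}, with constant probability
\[
\max_{\lambda'}\bar P_W(v_A^1+\rho\lambda')-\bar P_W(v_A^1)\ge\rho\delta-3\gamma\qquad\text{for all }W\in\mathcal W .
\]
This event is determined by the base and $Y_B$, so it has the same probability in the fresh experiment. There, by \eqref{eq:fresh}, with constant probability $\Gamma_A(W)\ge\rho\delta-4\gamma\ge\rho\delta/2$ for all $W\in\mathcal W$. This proves Lemma~\ref{lem:raise}.
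\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:start} and symmetry, we may assume $\Sens_A(1)$. Thresholds are at least $1$, so $\Price_B(1)$ holds. Lemma~\ref{lem:raise} then gives $\Sens_B(1+H/10)$, and hence $\Sens_B(1)$.

Now suppose that $\Sens_A(x_A)$ and $\Sens_B(x_B)$ hold. By Lemmas~\ref{lem:conflict} and~\ref{lem:raise}, they still hold after one of $x_A,x_B$ is increased by $H/10$. Starting from $x_A=x_B=1$, we repeat this step $\lceil80L/H\rceil$ times, a number that does not depend on $m$. At the end one of $x_A,x_B$ exceeds $4L$. This contradicts the definition of $\Sens$, and the theorem follows.\qed

\section{Randomized Mechanisms}

The proof uses the approximation ratio only on typical instances of finitely many distributions. This gives a stronger statement.

\begin{corollary}
For every $\eps\in(0,1)$ there are $c,p>0$ such that the following holds for all large $m$. Consider a distribution over deterministic truthful mechanisms for two bidders in $\mathcal V_\eps$, each using at most $2^{cm}$ bits. On some profile, its welfare is below $OPT/(2-\eps)$ with probability at least $p$.
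\end{corollary}
\begin{proof}
Take $c$ as in Theorem~\ref{thm:main}. If no $p$ works, there is a sequence of such distributions with $m\to\infty$ whose failure probability on every profile is $o(1)$. The ratio is used only in Lemma~\ref{lem:welfare}. That lemma is applied to boundedly many pairs of levels, in the main experiment and in one planted experiment for each test of each bidder. By averaging, we can fix a deterministic mechanism that, in each of these experiments, achieves the ratio on all pairs of levels with high probability. The conclusions of Lemma~\ref{lem:welfare} then hold with high probability, and the rest of the proof is unchanged.
\end{proof}

If a small constant probability of failure is acceptable, small curvature is easy. The next mechanism adds random rounding to the extended parallel second price auction of Fikioris and Fotakis \cite{FF20}, which is also used in \cite{Q26}.

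\begin{proposition}
For $n$ submodular bidders with curvature at most $\kappa>0$, there is a universally truthful mechanism with expected welfare $(1-O(\sqrt{n\kappa}))\,OPT$. It makes $O(nm)$ value queries and $n$ demand queries.
\end{proposition}
\begin{proof}
We may assume that $\kappa\le\frac12$. Let $\eta=\sqrt{n\kappa}$, draw $s$ uniformly from $[0,1)$, and consider the grid $\{e^{\eta(k+s)}:k\in\mathbb Z\}$. Round every positive value $v_i(\{j\})$ down to the grid. The \emph{leader} of item $j$ is the bidder with the highest rounded value, with ties broken by index. The price of $j$ for bidder $i$ is the infimum of the grid points at which he would be the leader. Each bidder buys a demanded bundle at his prices, leaving out items that have value $0$ for him.

A bidder's prices do not depend on his report, so the mechanism is truthful for every $s$. If $i$ buys $j$, then by submodularity $v_i(\{j\})$ is at least the price. It is also positive, so $i$ is the leader of $j$. Hence the bundles are disjoint.

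Fix an item $j$ with $v^*_j=\max_iv_i(\{j\})>0$. With probability $1-O(n\kappa/\eta)$, no interval $[(1-\kappa)v_i(\{j\}),v_i(\{j\})]$ contains a grid point. In this case every marginal value of the leader for $j$ exceeds his price, so he buys $j$. The item then adds at least $(1-\kappa)e^{-\eta}v_j^*$ to the welfare. The proposition follows since $OPT\le\sum_jv_j^*$.
\end{proof}

\appendix

\section{Missing Proofs}

\subsubsection*{Proof of Claim~\ref{claim:valid}}

First let $f=v^V+g$ with $g$ mild. For ordinary items $j,k$, the quadratic term of $v^V$ gives
\[
f(j\mid S\cup\{k\})-f(j\mid S)\le-\frac\beta{m^2}+\frac\beta{2m^2}=-\frac\beta{2m^2}.
\]
Adding $z$ lowers the marginal value of $j$ under $v^V$ by at least $\beta/m$. Hence $f(j\mid S\cup\{z\})-f(j\mid S)\le-\beta/(2m)$.

Every marginal value of an ordinary item $j$ is within $2\beta/m$ of $w_j/m$, and every marginal value of $z$ is within $3\beta$ of $V$. Since $w_j,V\ge1$, the function $f-f(\emptyset)$ is monotone and submodular, with curvature at most $6\beta<\eps$. Its values are bounded by a constant.

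Multiplying by a positive constant preserves these properties, and it changes the margins above only by a constant factor. Rounding changes every first or second difference by at most $2m^{-3}$, which is smaller than these margins for large $m$.\qed

\subsubsection*{Proof of Lemma~\ref{lem:layer}}

We construct a twice continuously differentiable function of $x\in[0,1]^M$ whose second partial derivatives are all nonpositive. Its restriction to $\{0,1\}^M$ is then submodular. In this proof $O(\cdot)$ hides only absolute constants.

For $y\in X$, let $s_y=\frac1{\sigma m}\sum_jy_jd_jx_j$, and let $s^*=\max_ys_y$. We want to approximate $\sigma s^*$. Each $s_y$ lies in $[-1,1]$ and is linear in $x$, with coefficients of absolute value at most $1/m$. Put $R=2/\gamma^2$. By Claim~\ref{claim:sparse}, at every point at most $R$ vectors have $|s_y|\ge\gamma$. Since $|X|>R$, we get $s^*\ge-\gamma$. Let $q=\lceil\log_2(R+1)\rceil$ and $I=\log_2(1/\gamma)$. Both are $O(\log(1/\sigma))$.

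\paragraph{A smooth maximum.} Define
\[
\psi(t)=\max\{e^{t/q}-1,0\},\qquad\phi(t)=\psi(t)^q,\qquad Z=1+\sum_{y\in X}\phi(t_y),\qquad G\bigl((t_y)_{y\in X}\bigr)=\ln Z .
\]
Since $q\ge3$, the function $\phi$ is twice continuously differentiable. Consider a point where at most $R$ of the $t_y$ are positive. For $t\ge0$ we have $\phi(t)\le e^t\le2^q(1+\phi(t))$. So $G$ is within $q$ of $\max\{0,\max_yt_y\}$.

Differentiating gives $\phi'=\psi^q+\psi^{q-1}$ and $0\le\phi''\le\psi^q+2\psi^{q-1}+\psi^{q-2}$. For $i=1,2$ we have $\psi^{q-i}\le2^i(\psi^q+2^{-q})$, as one sees by comparing $\psi$ with $\frac12$. Summing over the at most $2^q$ positive coordinates gives $\sum_y\phi'(t_y)\le3Z$ and $\sum_y\phi''(t_y)\le9Z$. Therefore the absolute values of the first partial derivatives of $G$ sum to at most $3$, and those of the second partial derivatives sum to at most $18$.

For $i=0,\ldots,I$, let
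\[
\Phi_i(x)=2^{-i}\,G\bigl((2^i(s_y-\gamma))_{y\in X}\bigr).
\]
Then $|\Phi_i-s^*|\le q2^{-i}+\gamma\le2q2^{-i}$. The first partial derivatives of $\Phi_i$ are $O(1/m)$, and the second ones are $O(2^i/m^2)$.

\paragraph{Combining the scales.} We use the accurate approximations only near bundles of size $k$. Let $\Delta=\frac1m(\sum_jx_j-k)$, let $\omega_i=1-\chi(2^i|\Delta|)$, and define
\[
\Phi=\Phi_0+\sum_{i=1}^I\omega_i\cdot(\Phi_i-\Phi_{i-1}).
\]
Call $\Phi_0$ the term with index $0$. The term with index $i$ vanishes unless $|\Delta|\le2^{-i}$. Since $|\Phi_i-\Phi_{i-1}|\le6q2^{-i}$, its first partial derivatives are $O(q/m)$ and its second ones are $O(q2^i/m^2)$.

The numbers $\omega_i$ are nonincreasing in $i$, so $\Phi$ is a convex combination of $\Phi_0,\ldots,\Phi_I$. An index $i<I$ has a positive coefficient only if $\omega_{i+1}<1$, and then $2^{-i}<4|\Delta|$. Therefore
\begin{equation}\label{eq:phi}
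|\Phi-s^*|\le8q|\Delta|+2q\gamma .
\end{equation}

\paragraph{Making the function submodular.} Let $\vartheta(t)=\sqrt{1+t^2}-1$. This function is convex and nonnegative. It satisfies $\vartheta(0)=0$, $|\vartheta'|\le1$ and $\vartheta(t)\ge|t|-1$, and $\vartheta''\ge\frac13$ on $[-1,1]$. For a large absolute constant $C\ge8$, define
\[
F=\sigma\Bigl(\Phi-Cq\sum_{i=0}^I2^{-i}\vartheta(2^i\Delta)\Bigr).
\]
Every second partial derivative of $2^{-i}\vartheta(2^i\Delta)$ is nonnegative, and it is at least $2^i/(3m^2)$ where $|\Delta|\le2^{-i}$. For large $C$ this outweighs the term of $\Phi$ with index $i$. So all second partial derivatives of $F$ are nonpositive.

The values of $F$ are $O(\sigma qI)$ and its first partial derivatives are $O(\sigma qI/m)$. For small $\sigma$ these are at most $\beta/8$ and $\beta/(8m)$ in absolute value.

The summand with $i=I$ is at least $|\Delta|-\gamma$. Together with \eqref{eq:phi}, this gives $F\le\sigma s^*+O(\sigma q\gamma)$ everywhere. When $\Delta=0$ the sum vanishes, and \eqref{eq:phi} gives $F\ge\sigma s^*-2\sigma q\gamma$. Since $\sigma q\to0$ as $\sigma\to0$, both errors are below $\gamma/100$.\qed

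\end{document}
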